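\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\def\R{{\bf R}}\def\Z{{\bf Z}}\def\Q{{\bf Q}}
\def\A{{\cal A}}\def\B{{\cal B}}\def\W{{\cal W}}\def\T{{\cal T}}
\def\E{{\cal E}}\def\K{{\cal K}}\def\N{{\cal N}}\def\S{{\cal S}}
\def\e{\varepsilon}\def\la{\lambda}\def\fa{\varphi}\def\th{\theta}
\def\vol{\operatorname{vol}}\def\dist{\operatorname{dist}}
\def\pf{\noindent{\it Proof.}~}\def\qed{\hfill$\square$\medskip}
\def\sub#1{\medskip\noindent{\bf #1}~~}
\begin{document}

\begin{center}
{\Large Return probabilities of random walks on polycyclic groups\\ up to a bounded factor}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider a symmetric random walk with finitely many steps on an arbitrary virtually polycyclic group of exponential growth. We first determine its return probability $p_n$ up to a bounded factor, as an integral over convex polytopes. From this we derive $p_n=n^\beta(\log n)^{O(1)}\exp(-\gamma n^{1/3})$, where $\gamma$ is given by a variational problem for a Dirichlet eigenvalue. Examples show that $\beta$ can change with the step law and that the logarithmic factor can be present.\footnote{{\it key words}: polycyclic group, return probability, absorbed random walk, convex polytope}
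\end{abstract}

\section*{Introduction}
Let $\Gamma$ be a virtually polycyclic group of exponential growth and $X_n$ the random walk on $\Gamma$ with step law $\mu$, started at the identity $e$. Throughout, $\mu$ is symmetric, its support is finite and generates $\Gamma$, and $\mu(e)>0$. The last condition is no restriction at even times, since one may pass to $\mu*\mu$. Our object is the order of magnitude of
$$p_n=P[X_n=e].$$

On groups of polynomial growth $p_n$ is asymptotic to a constant times a power of $n$ (Alexopoulos \cite{A2}). For our groups the classical result is
$$e^{-Cn^{1/3}}\le p_n\le e^{-cn^{1/3}}.$$
The upper bound is due to Varopoulos \cite{V} (see also \cite{HS}) and the lower one to Alexopoulos \cite{A1}; other proofs and extensions are in \cite{CGP}, \cite{PS}, \cite{Te}. These methods lose a constant factor in the exponent. Precise asymptotics, of the form $c_1n^{1/6}\exp(-c_2n^{1/3})$, were found by explicit computation for particular walks on lamplighter groups by Revelle \cite{R} and by Bartholdi and Woess \cite{BW}. Those groups are not polycyclic, and we know of no published determination of the order of $p_n$ on a polycyclic group of exponential growth. We give one for all such groups and all $\mu$.

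As in the problem of Donsker and Varadhan \cite{DV}, a returning walk confines itself. Its projection to a lattice $\Z^r$ stays in a polytope of size $n^{1/3}$, and its remaining coordinates fill a box in a nilpotent group. Moving one facet by a distance $O(1)$ changes both the cost of confinement and the volume of the box by bounded factors, so the facets must be located to within $O(1)$. We use H\"older's inequality for traces to reduce the problem to paths that are absorbed outside a polytope and touch each facet many times. We then show that such paths have bounded density on the box.

\section{Statements of Results}
We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. We put $L=n^{1/3}$. For a symmetric subset $\K$ of a nilpotent Lie algebra, $[\K]$ denotes the convex hull of $\K$ and all iterated brackets of its elements.

\sub{1.1.} We first describe $\Gamma$. Given $M=\Z^d$ and $s\ge1$, let $F$ be the lattice generated by $\exp M$ in the free nilpotent Lie group of step $s$ over $M\otimes\R$. The group $GL(M)$ acts on $F$. By Lemma \ref{str} below we can choose $M$, $s$, a finitely generated torsion-free nilpotent group $H$ acting on $M$, a homomorphism
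$$\varpi:\ G=F\rtimes H\longrightarrow\Gamma$$
with torsion-free image $\Gamma_1$ of finite index, and a surjective homomorphism $\pi:H\to\Z^r$ ($r\geq1$) with kernel $H_1$, such that:

\medskip
{\bf (a)} $M\otimes\R$ is an orthogonal sum of spaces $M_\chi$, indexed by linear forms $\chi$ that span the dual of $\R^r$. An element $g\in H$ acts on $M_\chi$ as $A(g)=e^{\chi(\pi g)}O(g)U(g)$. Here $O$ and $U$ are commuting representations, $O$ is orthogonal and trivial on $H_1$, and $U$ is unipotent.

{\bf (b)} Every eigencharacter of $H$ on $M\otimes{\bf C}$ has a Galois conjugate that is not unitary, and occurs in $\mathfrak e/[\mathfrak e,\mathfrak e]$, where $\mathfrak e$ is the Mal'cev Lie algebra of $\varpi(F)$.
\medskip

The groups $\tilde N=F\rtimes H_1$ and $N=\varpi(\tilde N)$ are nilpotent. Let $\mathfrak h,\mathfrak h_1,\mathfrak n$ be the Lie algebras of $H,H_1,N$. By (b), $\pi$ descends to $\Gamma_1$, with kernel $N$. Write $\Gamma=\Gamma_1T$ with a transversal $T$ and put $\pi(g\tau)=\pi(g)$ for $g\in\Gamma_1$, $\tau\in T$. Let $\Sigma$ be the limiting covariance of $\pi(X_n)/\sqrt n$.

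Each nonzero $\chi$ equals $a\chi_i$ with $a>0$, where $\chi_1,\dots,\chi_m$ are distinct forms of norm one. They positively span the dual of $\R^r$, because $|\det A(g)|=1$. For $h\in\R^m$ put
$$\Omega_h=\{x\in\R^r:\ \chi_i(x)\le h_i\ \mbox{ for all } i\},$$
and let $\la(h)$ be the principal Dirichlet eigenvalue of $-\frac12\nabla\cdot\Sigma\nabla$ in this polytope. Translations of $\Omega_h$ correspond to the subspace $\T=\{(\chi_i(x))_i:x\in\R^r\}$.

Consider iterated brackets, of length at least one, each of whose letters lies in some $M_\chi$ or in $\mathfrak h_1$. Give a letter in $M_{a\chi_i}$ the type $a{\bf e}_i\in\R^m$, and the other letters the type $0$. To a basis of $\mathfrak n$ made of images of such brackets attach the sum of the types of all its letters. Let $\W$ be the finite set of these sums and put $W(h)=\max_{w\in\W}w\cdot h$.

\begin{prop}\label{var}
The function $\la+W$ is convex and $\T$-invariant. It attains its minimum $\gamma$ at a point $h^*$ that is unique modulo $\T$, and $\Omega_{h^*}$ has $m$ facets. There is $w^*\in{\rm conv}\,\W$ such that $W(h^*)=w^*\cdot h^*$ and, for $h$ near $h^*$,
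\begin{equation}\label{quad}
\la(h)-\la(h^*)+w^*\cdot(h-h^*)\asymp\dist(h-h^*,\T)^2 .
\end{equation}
\end{prop}

We choose $h^*$ so that $0$ is an interior point of $\Omega_{h^*}$.

\begin{thm}\label{t1}
There is $\beta\in\R$ such that, as $n\to\infty$,
$$p_n=n^{\beta}(\log n)^{O(1)}\exp(-\gamma n^{1/3}).$$
\end{thm}

\sub{1.2.} Theorem \ref{t1} comes from an estimate with no logarithmic loss. Let $D_L$ be the sum over $k$ of the balls of radius $L^k$ in the $k$-th terms of the lower central series of $\mathfrak h$, and put $\A=\sqrt L\,(D_L\cap\mathfrak h_1)$. Choose $t_1,\dots,t_r\in H$ above the standard basis of $\Z^r$ and put $\sigma(x)=t_1^{x_1}\cdots t_r^{x_r}$ for $x\in\R^r$. Let $\Omega_h^i$ be the part of $\Omega_h$ where $\chi_i$ is within $1$ of its maximum. Define
$$\begin{array}{lll}
\omega_\chi=e^{ah_i},&{\cal R}_\chi=\exp[\A]\,\sigma(\Omega_h^i)&\mbox{if }\chi=a\chi_i,\\
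\omega_0=\sqrt n,&{\cal R}_0=\exp[\A]\,\sigma(\Omega_h)&\mbox{if }\chi=0,
\end{array}$$
$$\B=\B_h=\sum_\chi\omega_\chi\,{\rm conv}\{U(g)\xi:\ g\in{\cal R}_\chi,\ \xi\in M_\chi,\ |\xi|\le1\}.$$
Finally let $V_n(h)$ be the volume of $[\varpi(\A+\B)]$ in $\mathfrak n$.

\begin{thm}\label{t2}
Let $\e>0$ be small and ${\cal H}_n=\{h\in Lh^*+\T^\perp:|h-Lh^*|\le\e L\}$. Then
\begin{equation}\label{main}
p_n\asymp\int_{{\cal H}_n}\frac{e^{-n\la(h)}}{V_n(h)}\,dh .
\end{equation}
\end{thm}

\sub{1.3.} In many cases the integral is easily evaluated.

\begin{thm}\label{t3}
Suppose that $H_1$, $U$ and $M_0$ are trivial. Let $k$ be the dimension of the smallest face of ${\rm conv}\,\W$ that contains $w^*$. Then
$$p_n\asymp n^{(m-r-k)/6}\exp(-\gamma n^{1/3}).$$
\end{thm}

This covers $N\rtimes\Z^r$ whenever $\Z^r$ acts faithfully and semisimply on a torsion-free nilpotent group $N$, with no unitary eigencharacter on $N/[N,N]$.

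\medskip
{\sc Remark.} In (a) and (b) let $A\in SL_2(\Z)$ have eigenvalues $e^{\pm\kappa}$ with $\kappa>0$, and let $\omega$ be the determinant form on $\Z^2$. In both examples $\Omega_h$ is a rectangle, with sides $a$ and $b$. We take $\Sigma={\rm diag}(\sigma_1^2,\sigma_2^2)$, so that $\la=\frac{\pi^2}2(\sigma_1^2a^{-2}+\sigma_2^2b^{-2})$.

(a) {\it The exponent $\beta$ is not an invariant of the group.} Let $N$ be the Heisenberg group over $(\Z^2\oplus\Z^2,\omega\oplus\omega)$, and let $\Z^2$ act by $(A,I)$ and $(I,A)$. Then $W=\kappa(a+b+a\vee b)$. Theorem \ref{t3} gives $\beta=1/6$ if $1/2<\sigma_1^2/\sigma_2^2<2$, and $\beta=1/3$ otherwise. On a non-amenable group, dependence of the exponent on the step law was found by Cartwright \cite{C}.

(b) {\it The logarithm in Theorem \ref{t1} cannot be dropped.} Let $B\ne0$ be an $A$-invariant symmetric integral form. On $\Z^2\oplus\Z^2=\{(u,v)\}$ put $\omega'=\omega(u,u')$ and $\omega''=B(u,v')-B(u',v)$. Take two copies $X,Y$ of this lattice and extend $X\oplus Y$ centrally by $\Z^2$ with the cocycle $(\omega''_X+\omega'_Y,\ \omega'_X+\omega''_Y)$. Form the semidirect product with $\Z^3$, whose generators act by $A\oplus A$ on $X$, by $A\oplus A$ on $Y$, and by $(u,v)\mapsto(u,u+v)$ on both. Then
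$$V_n\asymp n^{7/2}e^{3\kappa(a+b)}\big(1\vee n^{-1/2}e^{\kappa|a-b|}\big).$$
For $\sigma_1=\sigma_2$, (\ref{main}) gives $p_n\asymp n^{-10/3}(\log n)\exp(-\gamma n^{1/3})$.

(c) We do not claim that the ratio of the two sides of (\ref{main}) converges.

\medskip
Section 2 collects preliminary lemmas. In Section 3 we estimate a Fourier integral that controls the walk in $M$. Theorem \ref{t2} is proved in Section 4, and Theorems \ref{t1} and \ref{t3} in Section 5. Proposition \ref{var} is proved in the Appendix.

\section{Preliminary Lemmas}
\sub{2.0.} Positive constants $c,C$ may depend on $\mu$, on the data of 1.1 and on the number $\delta$ of 2.2. Later we introduce a large integer $K$. The constants implied by $\lesssim$ may then depend on $K$, but those written $c,C$ do not, unless they carry it as a subscript. We ignore the rounding of lengths of time intervals. Three standard facts will be used.

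{\it Remez inequality} \cite{BG}. If $f$ is a polynomial map of bounded degree, $\K$ a convex body and $E\subset\K$ measurable, then $\sup_\K|f|\le C(\vol\K/\vol E)^C\sup_E|f|$.

{\it Balls and boxes.} A symmetric convex body $\K$ in a generating subspace of a nilpotent Lie algebra defines a left invariant Carnot--Carath\'eodory distance on the group. Its ball of radius $\rho$ lies between $\exp[c\rho\K]$ and $\exp[C\rho\K]$. The constants depend only on the dimension and the step, as one sees by replacing $\K$ with an ellipsoid and projecting from a free nilpotent group. In particular the volume of balls is doubling, uniformly in $\K$. Word balls of radius $L$ in $H$ are likewise comparable to $\exp D_L$ \cite{G}.

{\it Traces.} Let ${\cal G}$ be a group and $Z$ a finite set. An operator $B$ on $\ell^2({\cal G}\times Z)$ that commutes with left translations has the trace ${\rm Tr}\,B=\sum_zB((e,z),(e,z))$. The min-max principle holds, and so does H\"older's inequality for $\|B\|_p=({\rm Tr}|B|^p)^{1/p}$ \cite{FK}. For nonnegative kernels, $\|B\|_p$ is monotone in the kernel when $p$ is even, and $\|B\|_\infty$ is at most the norm of the kernel projected to $Z$.

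\sub{2.1.} We begin with the algebra.

\begin{lem}\label{str}
Data with the properties listed in 1.1 exist.
\end{lem}
\pf A torsion-free subgroup of finite index in $\Gamma$ contains a nilpotent normal subgroup $N_0$ and a nilpotent subgroup $H$ such that $N_0H$ has finite index (\cite{Se}, Chapters 2 and 3). Shrink $H$ so that its action on the Lie algebra $\mathfrak n_0$ has connected Zariski closure and its eigenvalues generate a torsion-free group. Then $\mathfrak n_0\otimes{\bf C}=\bigoplus\mathfrak n_\psi$, where $H$ acts on $\mathfrak n_\psi$ as a character $\psi$ times a unipotent representation. By Kronecker's theorem each $\psi\ne1$ has a non-unitary Galois conjugate. Replace $H$ by its product with $N_0\cap\exp\mathfrak n_1$; this is still nilpotent and has the same decomposition.

Let $\mathfrak e$ be the rational ideal generated by the $\mathfrak n_\psi$ with $\psi\neq1$. It is already generated by them as a subalgebra, so the trivial character does not occur in $\mathfrak e/[\mathfrak e,\mathfrak e]$. Let $\mathfrak m$ be the sum of the $\mathfrak n_\psi$ for which $\psi$ does occur there. This space is rational and generates $\mathfrak e$. Take an $H$-invariant lattice $M\subset\mathfrak m$ with $\exp M\subset N_0$. The resulting map $F\rtimes H\to\Gamma$ has image of finite index, because $\mathfrak n_0=\mathfrak e+\mathfrak n_1$.

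Let $\pi(g)=(\log|\psi(g)|)_\psi$. The image of $\pi$ is discrete, since algebraic integers of bounded degree with bounded conjugates are finite in number. All $\psi$ equal $1$ on its kernel. Finally $r\ge1$, since $\Gamma$ is not virtually nilpotent. \qed

The walk is a symmetric chain on $\Gamma_1\times T$. Lift its finitely many transitions symmetrically to $G$, and move part of the holding probability to a symmetric generating set of $\ker\varpi$. This gives an irreducible, symmetric, $G$-invariant kernel $P$ of finite range on $G\times T$ that projects to the walk. Its projection to $H\times T$ is called the {\it base chain}. Its projection $\bar P$ to the set $\Z^r\times T$ of {\it sites} $z=(x,\tau)$ is called the {\it site chain}. We write the $G$-coordinate at time $j$ as
$$f_jg_j=Y_j\sigma(x_j)\qquad(f_j\in F,\ g_j\in H,\ Y_j\in\tilde N),$$
and always start with $Y_0=e$.

Both sides of (\ref{main}) change by bounded factors if $n$ is changed by $O(1)$, or if $(\mu,n)$ is replaced by $(\mu^{*k},n/k)$; for $V_n$ this follows from the Remez inequality. We may therefore suppose that $n$ is divisible by any fixed integer and that $P\ge0$ as an operator. We may also suppose that $P$ gives positive probability to right multiplication by $\exp(\pm e_j)$, for a fixed basis $(e_j)$ of $M$.

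\sub{2.2.} Call $h$ {\it central} if $|h-Lh^*|\le2\e L$, and {\it admissible} if $\delta L\le h_i\le L/\delta$ for all $i$. Here $\delta$ is a small constant, so that central vectors are admissible. Let $|Y|$ be the distance from $e$ to $Y$ defined by $\A+\B$ on the Lie group of $\tilde N$. Put
$$v=\vol\B,\qquad v_F=\vol[\B],\qquad v_H=\vol[\A],$$
where $[\B]$ is formed in the Lie algebra of $F$. The support function of $\B$ is
$$\|\th\|_h=\sum_\chi\omega_\chi\sup_{g\in{\cal R}_\chi}|U(g)^{\sf T}\th_\chi|.$$

\begin{lem}\label{box}
Let $h$ be admissible and $\rho\ge1$.

{\bf (i)} $\log V_n(h)=W(h)+O(\log n)$.

{\bf (ii)} If $|fg|\le\rho$, then $g\in\exp[C\rho\A]$ and $f\in\exp[C\rho^C\B]$.

{\bf (iii)} The set $\{Y\in\tilde N:|Y|\le\rho\}$ has $\lesssim\rho^CV_n(h)$ images in $N$, and contains $\lesssim\rho^Cv_Fv_H/V_n(h)$ elements of $\ker\varpi$.

{\bf (iv)} In a suitable basis of $M$, $\B$ is comparable to a coordinate box with sides $\ell_j\in[e^{cL},e^{CL}]$.

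{\bf (v)} If $x_j\in\Omega_h$, then $|Y_j^{-1}Y_{j+1}|\lesssim n^{-1/2}+\sum_ie^{-c(h_i-\chi_i(x_j))}$.
\end{lem}
\pf (i) Up to factors $n^{\pm C}$, $\A$ is a unit ball and the part of $\B$ in $M_\chi$ is a ball of radius $\omega_\chi$. The volume of the convex hull of a symmetric set is comparable to the largest determinant formed from its elements.

(ii) The claim for $g$ follows by projection. If $g\in\exp[C\rho\A]$, then $g\exp[\A]\subset\exp(C\rho^C[\A])$, so the Remez inequality gives $A(g)\B\subset C\rho^C\B$. Hence the $F$-component of a horizontal path of length $\rho$ has length $\lesssim\rho^{C}$.

(iii) Fixed compact fundamental domains of $\tilde N$ and $N$ have diameter $o(1)$. So the number of lattice points in a ball of radius at least $1$ is comparable to its volume. This gives the first claim. For the second, multiply the kernel elements by lifts of the $\asymp V_n(h)$ images of the unit ball. The products are distinct and lie in the ball of radius $\rho+1$, whose volume is $\lesssim\rho^Cv_Fv_H$ by (ii).

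(iv) Minkowski reduction gives a basis in which $\B$ is comparable to a box. Its sides are comparable to the norms $\|\cdot\|_h$ of the dual basis vectors. By (b) and Liouville's inequality, a nonzero vector $\th$ of the dual lattice has $|\th_\chi|\gtrsim|\th|^{-C}$ for some $\chi\ne0$. Therefore $\|\th\|_h\ge n^{-C}(|\th|+e^{cL}|\th|^{-C})\ge e^{c'L}$. The upper bound follows from $v\le e^{CL}$.

(v) With $x=x_j$ and $x'=x_{j+1}$, the increment is $\sigma(x)f\sigma(x)^{-1}\cdot\sigma(x)g\sigma(x')^{-1}$, where $f\in F$ and $g\in H$ are bounded. The second factor is a product of at most $r+1$ conjugates of bounded elements by elements of length $O(L)$. Bounded elements have logarithm in $CL^{-1}D_L$, and such conjugations map $D_L$ into $CD_L$. So the logarithm of this factor lies in $CL^{-1}D_L\cap\mathfrak h_1=Cn^{-1/2}\A$.

The length of the first factor is at most a constant times the norm of $A(\sigma(x))$ from the unit ball to $\B$. On $M_0$ this norm is at most $n^{-1/2}$. On $M_{a\chi_i}$ it is $\lesssim e^{-au}(1+u)^C$ with $u=h_i-\chi_i(x)$, by the Remez inequality on a cap of $\Omega_h$. \qed

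\sub{2.3.} A subscript $h$ on a kernel means that the chain is absorbed when $x_j$ leaves $\Omega_h$. Let $e^{-\la_h}$ be the norm of $\bar P_h$, and $\fa_h\ge0$ a corresponding unit eigenvector. Put $b(z)=(1+\dist(x,\partial\Omega_h))/L$.

The site chain and the base chain satisfy the parabolic Harnack inequality \cite{HS}, \cite{D}. In particular, when they are absorbed outside a ball, their kernels in the middle of the ball have the usual Gaussian lower bound. We use this along chains of balls.

\begin{lem}\label{site}
{\bf (i)} If $\Omega_h$ contains a ball of radius $\delta L$, then $\la_h=\la(h)+O(1/n)$. If it contains no ball of radius $2\delta L$, then $\la_h\ge c(\delta L)^{-2}$, with $c$ independent of $\delta$.

{\bf (ii)} If $h$ is central and $a\le h$, then $n(\la_a-\la_h)\ge c(|h-a|\wedge L)-C$.

{\bf (iii)} If $h$ is central and $t\ge L^2$, then $\bar P_h^t(z,z')\lesssim e^{-t\la_h}L^{-r}b(z)b(z')$. Moreover $\fa_h\lesssim L^{-r/2}b$, and $\fa_h\gtrsim L^{-r/2}b^C$ where $b\ge C/L$.
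\end{lem}
\pf (i) Choose $\xi:T\to\R^r$ so that $x_j+\xi(\tau_j)$ is a martingale. Let $\fa$ be the Dirichlet eigenfunction of $\Omega_{h-C{\bf1}}$. Use $\fa(x+\xi(\tau)+y)$ as a test function, apply Schwarz's inequality along each step, and average over $y\in[0,1]^r$. This gives $1-e^{-\la_h}\le\la(h-C{\bf1})$.

Conversely, the Fourier transform turns $I-\bar P$ into a Hermitian matrix. Its least eigenvalue $e(\vartheta)$ equals $\frac12\vartheta\cdot\Sigma\vartheta+O(|\vartheta|^4)$ and is positive off $2\pi\Z^r$. If $\psi$ is a high convolution power of the indicator of the unit cube, then, summing over $\vartheta'\in\vartheta+2\pi\Z^r$,
$$\sum\tfrac12\vartheta'\cdot\Sigma\vartheta'\,|\hat\psi(\vartheta')|^2\le e(\vartheta),\qquad\sum|\hat\psi(\vartheta')|^2\ge1-Ce(\vartheta).$$
Convolving each $\fa_h(\cdot,\tau)$ with $\psi$ we get $\la(h+C{\bf1})\le\la_h/(1-C\la_h)$ when $\la_h$ is small. If the inradius is at least $\delta L$, scaling gives $\la(h\pm C{\bf1})=\la(h)+O(L^{-3})$. The eigenvalue of a convex domain is comparable to the inverse square of its inradius, which gives the second claim.

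(ii) Moving a facet outwards strictly lowers $\la$. By convexity and compactness, $\la(h-u{\bf e}_i)-\la(h)\ge cu/n$ for $0\le u\le\e L$. Now use (i) and monotonicity.

(iii) The free kernel at times $\asymp L^2$ is $\lesssim L^{-r}$. By the gambler's ruin estimate for the above martingale, the chain from $z$ survives that long with probability $\lesssim b(z)$. Cutting the time into three parts gives the bound for $t\asymp L^2$ (cf.\ \cite{U} for the one-dimensional bound of this form). For larger $t$, insert the operator norm in the middle. The upper bound for $\fa_h$ follows.

It implies that $\fa_h\gtrsim L^{-r/2}$ on $\gtrsim L^r$ sites with $b\ge c$. A chain of $O(1+|\log b(z)|)$ balls shows that this set is reached from $z$ before absorption with probability $\gtrsim b(z)^C$. Since $\fa_h$ is superharmonic, the lower bound follows. \qed

For central $h$ and $L^2\le t\le n$ we use two measures on the paths of length $t$ that stay in $\Omega_h$:
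$$\Q(\cdot)=e^{t\la_h}L^{-r}\sum_zP_z(\cdot),\qquad{\bf P}^\fa(\cdot)=e^{t\la_h}\sum_z\fa_h(z)E_z[\fa_h(z_t);\,\cdot\,].$$
The first has bounded mass and the second is a probability. Lemma \ref{site}(iii) has two consequences for $\tilde N$-invariant events. First, by bounding the Hilbert--Schmidt norm of the projected kernel,
\begin{equation}\label{op}
\|P_h^t\mbox{ restricted to paths in }E\,\|_\infty\le Ce^{-t\la_h}\Q(E)^{1/2}.
\end{equation}
Second, if $E_1,\dots,E_k$ concern time intervals separated by gaps of length at least $L^2$, then
\begin{equation}\label{ind}
\Q(E_1\cap\dots\cap E_k)\le C^k\prod\Q(E_j),
\end{equation}
where each factor on the right refers to its own interval.

\begin{lem}\label{tight}
Let $h$ be central and $Y^*=\max_{j\le t}|Y_j|$. Then ${\bf P}^\fa(Y^*>\rho)\lesssim\rho^{-2}$ and $\Q(Y^*>\rho)\lesssim\rho^{-c}$.
\end{lem}
\pf By Lemmas \ref{box}(v) and \ref{site}(iii), ${\bf E}^\fa|Y_1|^2\lesssim1/n$. Let $\Phi$ be the function $(\rho/2-|\cdot|)_+$ on the Lie group of $\tilde N$, normalized in $L^2$. By doubling, $\|\Phi(\cdot\,Y)-\Phi\|\lesssim|Y|/\rho$.

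Let $B\ge0$ be the operator $e^{\la_h}P_h$, absorbed also outside the support of $\Phi$. Its quadratic form at $\Phi\otimes\fa_h$ is at least $1-C/(n\rho^2)$. By Jensen's inequality that of $B^t$ is at least $1-C\rho^{-2}$. The latter is at most ${\bf P}^\fa(Y^*\le\rho)$, which proves the first bound.

For $y\ge C/L$, the paths that begin or end in $\{b\le y\}$ have $\Q$-mass $\lesssim y$. On the other paths $\Q\lesssim y^{-C}{\bf P}^\fa$. Thus $\Q(Y^*>\rho)\lesssim\rho^{-c}+L^{-1}$. As $Y^*\lesssim n$, the last term is absorbed by decreasing $c$. \qed

\begin{lem}\label{base}
Let $h$ be central and $L^2\le t\le n$. The absorbed base chain goes in $t$ steps from a given point above $z$ to a given point above $z'$ with probability
$$\lesssim e^{-t\la_h}L^{-r}b(z)b(z')\,(n/t)^C/v_H .$$
\end{lem}
\pf Since $v_H\le n^C$, Lemma \ref{site}(iii) settles the case $t\le L^{5/2}$. Let $B$ be $e^{L^2\la_h}$ times the $L^2$-step kernel, acting on functions from the sites to $\ell^2(H_1)$. Split off $L^2$ steps at each end and use Lemma \ref{site}(iii) and Schwarz's inequality. It then suffices to prove
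\begin{equation}\label{trB}
{\rm Tr}\,B^k\lesssim(L/k)^C/v_H\qquad(\sqrt L\lesssim k\le L).
\end{equation}

Put $\S=H_1\cap\exp D_L$, and let $\nu$ be the convolution square of the uniform law on $\S^3$. We have $|\S^3|\lesssim|\S|$, and word balls of radius $L$ in $H$ have $\asymp L^r|\S|$ points. Fix a small $b_0$ and put $\Pi(z,z')=L^{-r}{\bf1}(b(z)\wedge b(z')\ge b_0)$. Chaining a bounded number of balls shows that $B\ge c\,\Pi\otimes\nu$ entrywise.

The projection $\bar B$ to the sites has norm $1$. A nonnegative unit eigenvector of $\bar B-c\Pi$ with eigenvalue at least $1/2$ is $\lesssim L^{-r/2}b$, so the quadratic form of $\Pi$ at it is $\gtrsim1$. Hence $\bar B-c\Pi\le1-c'$, and by convexity $\bar B-cy\Pi\le1-c'y$ for $0\le y\le1$.

Suppose that $\sum_{b(z)\ge b_0}f(z)$ lies in the spectral subspace $\{\nu\le1-y\}$, and put $\bar f(z)=\|f(z)\|$. Then
$$\langle f,Bf\rangle\le\langle\bar f,(\bar B-cy\Pi)\bar f\rangle\le(1-c'y)\|f\|^2 .$$
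By min-max, ${\rm Tr}\,{\bf1}(B>1-c'y)\le\psi(e)$, where $\psi$ is the convolution kernel of the projection ${\bf1}(\nu>1-y)$.

As $\nu\gtrsim1/|\S|$ on $\S^2$, we have $\|\psi(\cdot\,g)-\psi\|^2\lesssim j^2y\|\psi\|^2$ for $g\in\S^j$. So $\psi\ge\psi(e)/2$ on $\S^j$ for $j=\lfloor cy^{-1/2}\rfloor$. Since $\|\psi\|^2=\psi(e)$, this gives $\psi(e)\le4/|\S^j|$. For $j\ge1$, subdividing geodesics shows that
$$|\S^j|\gtrsim\vol[j(D_L\cap\mathfrak h_1)]\gtrsim v_H(1\wedge j/\sqrt L)^C.$$
Integration in $y$ yields (\ref{trB}); the range where $j=0$ contributes only $O(L^re^{-ck})$. \qed

\section{Estimation of the Fourier integral}
Given a path of the base chain, put $A_j=A(g_j)^{\sf T}$. These maps preserve the dual lattice of $M$, and $\|A_{j\pm1}A_j^{-1}\|\le C_0$. Write $\|\cdot\|_\Z$ for the distance to that lattice. For a time interval $I$ put
$$q_I(\th)=\sum_{j\in I}|A_j\th|^2,\qquad\kappa(\th)=\sum_j\|A_j\th\|_\Z^2,$$
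and let $q$ be $q_I$ for the whole path. The function $\kappa$ lives on the dual torus. The next lemma adapts the counting argument of Erd\H os and Kahane (see \cite{PSS}).

\begin{lem}\label{EK}
There is $\e_0>0$ with the following property. Let $k\ge1$. Suppose either that $J=\log\det q$, or that there are $2k$ disjoint intervals $I$ with $\det q\le e^J\det q_I$. Then for $0<\eta\le1$,
$${\rm meas}\{\kappa\le\e_0^2k\}\le Ck^{1+d/2}\eta^{-k}e^{C\eta J}(\det q)^{-1/2}.$$
\end{lem}
\pf Consider the second case and let $\kappa(\th)\le\e_0^2k$. One of the intervals, say $I$, contributes at most $\e_0^2$ to $\kappa(\th)$. Lift $\th$ so that $|A_j\th|=\|A_j\th\|_\Z$ at one time $j\in I$. If $C_0\e_0$ is small, this equality propagates through $I$. Hence $\th\in\e_0D$, where $D=\{q_I\le1\}$.

Go through the remaining times, first rightwards from $I$ and then leftwards. Call $j$ a {\it record} if $\sup_D|A_j\cdot|>2$, and in that case replace $D$ by $D\cap\{|A_j\cdot|\le1\}$. The supremum is always at most $2C_0$, because a neighbour of $j$ has already been treated. Each record removes a fixed fraction of the volume of $D$, and $D$ always contains $\{q\le1\}$. So there are at most $CJ$ records. They do not depend on $\th$.

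Along the way we divide our points $\th$ into cells so that differences within a cell lie in $2\e_0D$. At a record $j$, the points of a cell with $\|A_j\th\|_\Z\le\e_0$ form one new cell. Indeed, for two such points $A_j(\th-\th')$ has norm at most $4C_0\e_0$ and is within $2\e_0$ of the lattice, so its norm is at most $2\e_0$. The other points are divided into $C$ cells according to the position of $A_j\th$. Each $\th$ meets this second alternative at most $k$ times. The number of final cells is therefore at most
$$\sum_{l\le k}\binom{CJ}{l}C^l\le\eta^{-k}e^{C'\eta J}.$$
In a final cell $|A_j(\th-\th')|\le4\e_0$ for all $j$. Hence $q(\th-\th')=\kappa(\th-\th')\le4\e_0^2k$, and the cell has measure at most $Ck^{d/2}(\det q)^{-1/2}$. Now sum over the $2k$ intervals.

In the first case let $I$ be a single time, and begin by cutting the torus into a bounded number of cells. \qed

Divide a time interval into $2d+1$ pieces of equal length $t$. Let $\E_u$ be the event that in every even-numbered piece $\max_j\chi_i(x_j)\ge h_i-u$ for all $i$. Since $U$ is polynomial, for admissible $h$ we have
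\begin{equation}\label{crude}
\det q\ge n^{-C}e^{-Cu}v^2\qquad\mbox{on }\E_u .
\end{equation}

\begin{lem}\label{det}
Let $h$ be central, $t\ge L^2$ and $1\le u\le\e L$. Then $\Q(\E_u^c)\le Ce^{-cut/n}$, and for $y\ge0$,
$$\Q(\E_u,\ \det q\le e^{-y}v^2)\le C(n/t)^Ce^{Cu-cy}.$$
\end{lem}
\pf The first bound follows from Lemma \ref{site}(ii).

Let $q_l$ be the form of the $2l$-th piece. Choose successively $\th_l$ with $\|\th_l\|_h=1$ that annihilates $\xi_1,\dots,\xi_{l-1}$, and $\xi_l\in M\otimes\R$ such that $\langle\xi_l,\cdot\rangle^2\le q_l$, with equality at $\th_l$. Then
$$\det q\ge\det(\xi_1,\dots,\xi_d)^2\gtrsim v^2\prod_lq_l(\th_l).$$
The vector $\th=\th_l$ is determined before the $(2l-1)$-th piece begins. By Lemma \ref{tight}, with $\rho=e^{c'y}$ and $c'$ small, it suffices to show that
\begin{equation}\label{small}
\Q(\E_u,\ Y^*\le\rho,\ q_l(\th)\le e^{-2y})\lesssim(\rho n/t)^Ce^{Cu-cy}.
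\end{equation}

Choose $\chi$ so that $f(g)=\omega_\chi|U(g)^{\sf T}\th_\chi|$ has supremum $\gtrsim1$ on ${\cal R}_\chi$. In the coordinates $g=\exp(\zeta)\sigma(x)$, $\zeta\in\mathfrak h_1$, the function $f^2$ is a polynomial and Haar measure is Lebesgue measure. Right multiplication by a bounded element changes $f$ by a bounded factor. So the number of lattice points in a sublevel set of $f$ is bounded by the volume of a comparable sublevel set in a slightly larger region. We bound that volume by the Remez inequality.

Let $\chi=a\chi_i$. On the event in (\ref{small}), the $2l$-th piece visits a point with
$$\zeta\in C\rho^C[\A],\qquad\chi_i(x)\ge h_i-u,\qquad f\le e^{au-y}.$$
There are $\lesssim\rho^Cv_H\,uL^{r-1}e^{c(au-y)}$ such points. Apply Lemma \ref{base} from the beginning of the preceding piece, and Lemma \ref{site}(iii) to the time after the visit. Each point then has weight $\lesssim L^{-r}(u/L)^2(n/t)^C/v_H$ at each time. Summing over at most $n=L^3$ times gives (\ref{small}).

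Let $\chi=0$. Then $f^2\le2e^{-2y}n/t$ at half of the times of the piece. There are $\lesssim\rho^Cv_HL^r(e^{-y}n/t)^c$ such points, each of weight $\lesssim L^{-r}(n/t)^C/v_H$ at each time. Markov's inequality gives (\ref{small}). \qed

\begin{lem}\label{four}
Fix $R\ge1$ and $c_1>0$, and let $K$ be large. For paths of length $n/2K$ put $\Lambda=v\int e^{-c_1K\kappa(\th)}d\th$. There is $\eta=e^{-cK}$ such that:

{\bf (i)} if $h$ is admissible, then $\Lambda\lesssim n^Ce^{C\eta L}$ on $\E_R$;

{\bf (ii)} if $h$ is central, then $\Q(\E_R,\ \Lambda>\rho)\lesssim\rho^{-c}$.
\end{lem}
\pf Take $\eta=\exp(-c_1K\e_0^2/2)$. If $J_k$ is an allowed value of $J$ for $k$ in Lemma \ref{EK}, then
\begin{equation}\label{sum}
\Lambda\lesssim v(\det q)^{-1/2}\sum_{k\ge1}e^{-k+C\eta J_k}.
\end{equation}
We may always take $J_k=\log\det q\le CL$. Together with (\ref{crude}) this gives (i). It also bounds the terms with $k>cL/K$ by $e^{-k/2}$, since $\eta K$ is small.

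For $k\le cL/K$ divide the time into $8k+1$ equal intervals and keep the $4k$ even-numbered ones. Lemma \ref{det} with $u=c'y$ shows that each of them satisfies
$$\Q\big(\log(v^2/\det q_I)>y\big)\le Ce^{-cy/(Kk)}.$$
Here the bound is trivial for $y\le Kk$, and the event is empty for $y>CL$. Let $J_k'$ be the $2k$-th smallest of the numbers $\log^+(v^2/\det q_I)$. By (\ref{ind}), $\Q(J'_k>y)\le C^ke^{-cy/K}$. Therefore
$$\int e^{C\eta J_k'}d\Q\lesssim e^{C'\eta Kk}\le e^{k/2}.$$
Take $J_k=J_k'+\log^+(\det q/v^2)$ in (\ref{sum}). We obtain $\Lambda\lesssim(1\vee v^2/\det q)^{1/2}\,\Xi$ with $\int\Xi\,d\Q\lesssim1$. Lemma \ref{det} with $u=R$ now gives (ii). \qed

\section{Estimation of $p_n$}
We first pass from $M$ to $F$. The argument is a local form of the quasirandomness bound of Gowers \cite{Go}: a representation with an oscillating central character has small matrix coefficients.

\begin{lem}\label{nil}
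There is an integer $C_1$ with the following property. Let $h$ be admissible, $\rho\geq1$, $p$ even, and $\nu$ a subprobability on $F\cap\exp[\rho\B]$. If its image $\bar\nu$ on $M$ satisfies $\|\bar\nu\|_p^p\le\rho/v$, then $\|\nu\|_{C_1p}^{C_1p}\le C(p\rho)^C/v_F$.
\end{lem}
\pf As $GL(M)$ preserves $F$, we may work in the basis of Lemma \ref{box}(iv). Give each Hall basis element the product of the lengths $\ell_j$ of its letters. Let $v_k$ be the product of the lengths of all Hall elements of degree at most $k$, so that $v_1\asymp v$ and $v_s\asymp v_F$. Let $F_k$ be the image of $F$ in the free group of step $k$. We prove the corresponding bound on $F_k$ by induction, enlarging $p$ and $\rho$ at each step.

Put $\nu'=(\nu*\check\nu)^{*p/2}$ on $F_k$. By hypothesis its image on $F_{k-1}$ is bounded by $\rho/v_{k-1}$, since it is largest at $e$. Let $Z$ be the kernel of $F_k\to F_{k-1}$, and $\pi_\zeta$ the representation induced from $\zeta\in\hat Z$. Then
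\begin{equation}\label{pl}
\nu'^{*(l+2)}(e)\le\frac\rho{v_{k-1}}\int_{\hat Z}\|\pi_\zeta(\nu')\|^l\,d\zeta .
\end{equation}

A Hall element of degree $k$ is the bracket of two Hall elements, of lengths $I$ and $J$, say. Let $a,b\in F_k$ be the exponentials of fixed multiples of these two, and write $\zeta([a,b])=e^{2\pi i\alpha}$. The elements $a^ib^j$ with $0\le i<I$, $0\le j<J$ have bounded norm for the distance defined by $\B$. Apply Schwarz's inequality, the bound on the image of $\nu'$, and an average over right translations by these elements. This gives
$$\|\pi_\zeta(\nu')\|^2\le C(p\rho)^C\sup_{f,f'}\frac1{IJ}\sum_{i,j}|\langle b^jf,a^{-i}f'\rangle|^2,$$
where $f,f'$ are unit vectors. By the large sieve inequality the average over $j$ is at most $C\sum_Em_f(E)m_{a^{-i}f'}(E)$. Here $E$ runs over a partition of the circle into arcs of length $1/J$, and $m_f$ is the spectral measure of $b$. The measure $m_{a^{-i}f'}$ is $m_{f'}$ rotated by $\pm i\alpha$. So the supremum is at most a constant times
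$$y(\alpha)=I^{-1}\#\{|i|<I:\ \|i\alpha\|_\Z\le2/J\}.$$

By Vinogradov's lemma (\cite{GT}, Lemma 3.2), if $y(\alpha)\ge y\ge(I\wedge J)^{-c}$, then $\|l\alpha\|_\Z\le Cy^{-C}/(IJ)$ for some $1\le l\le Cy^{-C}$. Hence
$${\rm meas}\{\alpha:y(\alpha)\ge y\}\le Cy^{-C}/(IJ).$$
For smaller $y$ the same bound is trivial once $C$ is large, because $I,J\in[e^{cL},e^{CL}]$.

The numbers $\alpha$ of the different Hall elements of degree $k$ are independent and uniform under $d\zeta$. So the set where $\|\pi_\zeta(\nu')\|\ge y$ has measure at most $C(p\rho/y)^Cv_{k-1}/v_k$. Taking a fixed $l>C$ in (\ref{pl}) completes the induction. \qed

To apply Section 3 we need some randomness in $F$ at every step. Let $\Delta=\frac1{4d}\sum_j(2-R_j-R_j^{-1})$, where $R_j$ is right multiplication by $\exp e_j$. Then $0\le\Delta\le1$. For a small $\alpha>0$ put
$$P''=P+5\alpha\Delta,\qquad P'=(1-\alpha\Delta)P''(1-\alpha\Delta).$$
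These are symmetric Markov kernels, nonnegative as operators, with the same base chain as $P$. Thus Sections 2 and 3 apply to $P'$. With $D=1-P''$ we have $\Delta D+D\Delta\ge-\Delta^2-D^2$ and $D^2\le2(1-P)^2+50\alpha^2\Delta$. Therefore
\begin{equation}\label{PP}
P'\ge P''-3\alpha\Delta-\alpha D^2\ge P-2\alpha(1-P)^2 .
\end{equation}
Under $P'$, given the base path, the image of $f_t$ in $M$ has characteristic function bounded by $e^{-c_0\kappa(\th)}$ for some $c_0>0$.

Fix a large $R$. Say that a path {\it has extremes} $h$ if $h_i-R<\max_j\chi_i(x_j)\le h_i$ for all $i$. For each path, the set of such $h$ has measure $R^m$. Put $K'=2(2d+1)K$. Let $D_h$ be the kernel of $n/K'$ steps of $P'$, restricted to paths with extremes $h$ and projected to $\Gamma$. It is symmetric and $N$-invariant.

\begin{prop}\label{touch}
Let $K$ be a large multiple of $4C_1$. If $h$ is central, then
$${\rm Tr}\,D_h^{K'/2}\lesssim e^{-n\la_h/2}/V_n(h).$$
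If $h$ is admissible, the same holds with an extra factor $n^Ce^{C\eta L}$, where $\eta=e^{-cK}$.
\end{prop}
\pf The left side is ${\rm Tr}\,S^K$ with $S=D_h^{2d+1}$. The paths of $S$ have length $t=n/2K$ and belong to $\E_R$. Put $p=K/2C_1$ and define $\Lambda$ with $c_1K=c_0p$. Let $h$ be central. Write $S=\sum S_\rho$, where $\rho=1,2,4,\dots$ and $S_\rho$ comes from the paths in $G\times T$ with $\rho\le1\vee\Lambda\vee Y^*<2\rho$. By (\ref{op}) and Lemmas \ref{tight} and \ref{four},
\begin{equation}\label{S1}
\|S_\rho\|_\infty\lesssim e^{-t\la_h}\rho^{-c}.
\end{equation}

We next bound $\|S_\rho\|_{K/2}^{K/2}$ before projection to $\Gamma$. Given the base path, the $F$-component of $S_\rho$ is a subprobability $\nu$. It is supported in $\exp[C\rho^C\B]$ and satisfies $\|\bar\nu\|_p^p\le2\rho/v$. Lemma \ref{nil} gives $\|\nu\|_{K/2}^{K/2}\lesssim\rho^C/v_F$.

The trace of $(S_\rho S_\rho^*)^{K/4}$ is a sum over closed base paths made of $K/2$ blocks. For each of them the $F$-component is the convolution of $K/2$ such measures, up to reflections and automorphisms of $F$. These operations preserve the norms, so by H\"older's inequality the mass at $e$ is $\lesssim\rho^C/v_F$. By Lemma \ref{base} the closed base paths have total weight $\lesssim e^{-n\la_h/4}/v_H$.

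A positive definite kernel is largest at $e$. Hence projection to $\Gamma$ multiplies the trace by at most the number of elements of $\ker\varpi$ of norm at most $K\rho$. By Lemma \ref{box}(iii) we get, on $\Gamma$,
\begin{equation}\label{S2}
\|S_\rho\|_{K/2}^{K/2}\lesssim\rho^Ce^{-n\la_h/4}/V_n(h).
\end{equation}
Combining (\ref{S1}) and (\ref{S2}),
$$\|S_\rho\|_K^K\lesssim\rho^{C-cK/2}e^{-n\la_h/2}/V_n(h).$$
Here $c$ and $C$ do not depend on $K$. For large $K$ we can therefore sum the norms $\|S_\rho\|_K$ over $\rho$.

For admissible $h$ no decomposition is needed. By Lemmas \ref{four}(i) and \ref{box}(v), all paths have $\Lambda\vee Y^*\lesssim n^Ce^{C\eta L}$. The closed base paths have weight $\lesssim L^re^{-n\la_h/4}$, and $v_H\le n^C$. The proof of (\ref{S2}) then gives the claim. \qed

\noindent{\it Proof of Theorem \ref{t2}.} Put $z(h)=e^{-n\la(h)}/V_n(h)$. For central $h$ it changes by a bounded factor when $h$ changes by $O(1)$, by the Remez inequality. By Lemma \ref{box}(i),
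\begin{equation}\label{z}
z(h)=n^{O(1)}\exp\{-L(\la+W)(h/L)\}.
\end{equation}

{\it Lower bound.} Let $B_h$ be the kernel of $n/2$ steps of the original walk, restricted to paths with extremes $h$. The lattice $\Z^r$ acts on the vectors $h$ through $\T$. Integrating a diagonal entry over all $h$ amounts to integrating the trace over $\R^m/\Z^r$. Thus
$$p_n\gtrsim\int_{\R^m/\Z^r}{\rm Tr}\,B_h^2\,dh .$$
Let $h$ be central. By Lemma \ref{site}(ii), the ${\bf P}^\fa$-probability of not having extremes $h$ is at most $Ce^{-cR}\le1/4$; this fixes $R$. By Lemma \ref{tight}, $Y^*\le C$ with probability at least $3/4$. On this event $\varpi(Y_{n/2})$ takes $\lesssim V_n(h)$ values. Schwarz's inequality now gives ${\rm Tr}\,B_h^2\gtrsim e^{-n\la_h}/V_n(h)\asymp z(h)$. This proves the lower bound. In particular $p_n\ge n^{-C}e^{-\gamma L}$.

\smallskip
{\it Upper bound.} Project $P$ and $P'$ to $\Gamma$, and take the trace over $T$. The part of the spectrum where $1-P>CL^{-2}$ contributes $o(p_n)$ to ${\rm Tr}\,P^n=|T|p_n$. On the rest, $n(1-P)^2=o(1)$. So (\ref{PP}) and min-max give $p_n\lesssim{\rm Tr}\,P'^n$.

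We first discard closed paths whose projection to $\Z^r$ has large diameter. By (b), each eigencharacter $\psi$ admits a linear form $\vartheta\ne0$ on $M$ that factors through $\mathfrak e/[\mathfrak e,\mathfrak e]$ and satisfies $\vartheta\circ A(g)=\psi(g)\vartheta$. If the walk returns, then $\varpi(f_n)\in\varpi(F)\cap\varpi(H)$. The group $H$ acts unipotently on this intersection, so $\vartheta(f_n)=0$.

If the diameter is at least $l$, then for some $\psi$ there are $cl$ times at which the values $|\psi(g_j)|$ increase by a large fixed factor. Condition on everything except one step of $1-\alpha\Delta$ at each of these times. Different values of $\vartheta$ on these steps give different values of $\vartheta(f_n)$. So the return has conditional probability at most $e^{-c'l}$. Hence diameters above $C_2L$ may be discarded, for some $C_2$.

Now let $B_a$ be the kernel of $n/2K'$ steps of $P'$ with extremes $a$. What remains is at most a constant times
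$$\int{\rm Tr}(B_{a_1}\cdots B_{a_{2K'}})\,da_1\cdots da_{2K'},$$
taken modulo $\Z^r$, over a region of polynomial volume in which all polytopes have diameter $O(C_2L)$. Apply H\"older's inequality to each of the two cyclic pairings of neighbours and take the geometric mean:
\begin{equation}\label{hol}
{\rm Tr}(B_{a_1}\cdots B_{a_{2K'}})\le\prod_{j=1}^{2K'}\Big(\|B_{a_j}B_{a_{j+1}}\|_{K'}^{K'}\Big)^{1/2K'} .
\end{equation}

Consider one pair $a,a'$ and put $h=a\vee a'$. If $\Omega_h$ contains no ball of radius $2\delta L$, Lemma \ref{site}(i) gives $\|B_aB_{a'}\|_{K'}^{K'}\le e^{-(\gamma+1)L}$, provided $\delta$ is small. Otherwise a translate of $h$ is admissible, again for small $\delta$. Since $B_aB_{a'}\le D_h$ entrywise,
\begin{equation}\label{pair}
\|B_aB_{a'}\|_{K'}^{K'}\le\|B_aB_{a'}\|_\infty^{K'/2}\,{\rm Tr}\,D_h^{K'/2}\le e^{-n(\la_a+\la_{a'})/4}\,{\rm Tr}\,D_h^{K'/2}.
\end{equation}
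If $\dist(h-Lh^*,\T)>\e L$, then Propositions \ref{var} and \ref{touch} and (\ref{z}) bound this by $e^{-(\gamma+c)L}$, once $K$ is large. If not, we translate $h$ to within $O(1)$ of ${\cal H}_n$. Then Proposition \ref{touch} and Lemma \ref{site}(ii) bound (\ref{pair}) by a constant times $z(h)e^{-c|a-a'|}$.

In every case the bound is at most $n^Ce^{-\gamma L}$. So tuples in which some pair is not of the last kind contribute $O(e^{-(\gamma+c_K)L})=o(p_n)$. For the other tuples, the inequality of arithmetic and geometric means bounds (\ref{hol}) by a constant times
$$\sum_jz(a_j\vee a_{j+1})\exp\Big\{-c_K\sum_l|a_l-a_{l+1}|\Big\},$$
each $z$ being evaluated at the translate just chosen. Integrating out the differences $a_l-a_{l+1}$ gives $p_n\lesssim\int_{{\cal H}_n}z(h)\,dh$. \qed

\section{Estimation of the integral over polytopes}
Put $g(h)=n\la(h)+w^*\cdot h-\gamma L$. By (\ref{quad}), $g(h)\asymp|h-Lh^*|^2/L$ on ${\cal H}_n$. Theorem \ref{t2} reads
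\begin{equation}\label{I}
p_ne^{\gamma L}\asymp\int_{{\cal H}_n}\frac{e^{-g(h)}}{V_n(h)e^{-w^*\cdot h}}\,dh .
\end{equation}
Let $\N=\{h:W(h)=w^*\cdot h\}$. This is the normal cone of ${\rm conv}\,\W$ at $w^*$, and it contains $h^*$ and $\T$. Since $W$ is piecewise linear,
\begin{equation}\label{cone}
W(h)-w^*\cdot h\asymp\dist(h,\N).
\end{equation}

\noindent{\it Proof of Theorem \ref{t3}.} Here $V_n\asymp e^W$. The cone $\N/\T$ has dimension $m-k-r$. By (\ref{cone}), the integrand in (\ref{I}) decays exponentially away from this cone, and it is Gaussian of width $\sqrt L$ along it. So the integral is $\asymp L^{(m-k-r)/2}$. \qed

\noindent{\it Proof of Theorem \ref{t1}.} Group the determinants that compute $V_n$ by their total type. This gives
$$V_n(h)\asymp\max_{w\in\W}e^{w\cdot h}P_w(h,L),$$
where the $P_w$ are semialgebraic and $n^{-C}\le P_w\le n^C$. By the Remez inequality, $P_w(h',L)\lesssim(1+|h-h'|)^CP_w(h,L)$ for central $h,h'$.

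Let $P_*=\max_\alpha\prod_wP_w^{\alpha_w}$, where $\alpha$ runs over the finitely many extreme probability vectors on $\W$ with mean $w^*$. The denominator in (\ref{I}) is $\gtrsim P_*(h)$. By (\ref{cone}) it is also at least $n^{-C}e^{c\dist(h,\N)}$, so points farther than $C\log n$ from $\N$ are negligible.

Conversely, let $\dist(h,\N)\le1$. By linear programming duality the system
$$(w-w^*)\cdot h'\le\log P_*(h)-\log P_w(h)\qquad(w\in\W)$$
is solvable. The point $h$ violates it by $O(\log n)$, so there is a solution $h'\in h+\T^\perp$ within $O(\log n)$ of $h$. In a unit ball about $h'$ the denominator is at most $(\log n)^CP_*(h)$.

Let $I(L,\tau)$ be the integral of $1/P_*$ over those $h\in{\cal H}_n$ with $\dist(h,\N)\le1$ and $|h-Lh^*|\le\tau\sqrt L$. Summing over a net of mesh one, we conclude that for each fixed $\tau_0\geq1$
\begin{equation}\label{sand}
(\log n)^{-C}I(L,\tau_0)\lesssim p_ne^{\gamma L}\lesssim(\log n)^C\sum_{1\le\tau\le\log L}e^{-c\tau^2}I(L,\tau).
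\end{equation}

The function $P_*$ is definable in the real field with all power functions, which is o-minimal and polynomially bounded \cite{M}. If $0\le f\le L^C$ on an interval of length at most $L^C$, then $\int f$ and $\sup_yy\,{\rm meas}\{f\ge y\}$ agree up to a factor $O(\log L)$ and an additive error that can be made any fixed negative power of $L$. The supremum is definable in the parameters when $f$ is, because $\{f\ge y\}$ is a union of boundedly many intervals. Iterating over the coordinates, we get a definable $\tilde I$ with $I=(\log L)^{O(1)}\tilde I$ for $1\le\tau\le\log L$.

By \cite{M}, Proposition 5.2, for each $\tau$ we have $\tilde I(L,\tau)\sim a(\tau)L^{b(\tau)}$, where $b$ takes finitely many values. So $b(\tau)$ equals a constant $b$ for $\tau\ge\tau_0$. Both $a(\tau)$ and the threshold in $L$ beyond which $\tilde I\le2a(\tau)L^b$ are definable, hence polynomially bounded in $\tau$. Thus $\tilde I(L,\tau)\lesssim\tau^CL^b$ for $\tau_0\le\tau\le\log L$. Since $I$ increases with $\tau$, (\ref{sand}) gives the theorem with $\beta=b/3$. \qed

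\section{Appendix}
Here we prove Proposition \ref{var}. Convexity of $\la$ goes back to Brascamp and Lieb \cite{BL}. For linear $W$ the minimization is the Minkowski problem for the eigenvalue studied by Jerison \cite{J}. For the quantitative statement we use a coupling in the spirit of Borell \cite{B}. We change coordinates so that $\Sigma=I$, and renormalize the $\chi_i$. In this section $\fa_a$ is the positive unit eigenfunction of the Laplacian in $\Omega_a$. It is Lipschitz, since $\Omega_a$ is convex.

{\it Existence and facets.} For $w\in\W$, $\sum w_i\chi_i(\pi g)$ is the logarithm of the modulus of the determinant of $g$ on $\mathfrak n$, which is zero. So $W$ is $\T$-invariant. By (b), every basis used in defining $\W$ contains a letter from each $M_\chi$ with $\chi\ne0$. So all $w_i$ are positive. Hence $\la+W$ tends to infinity when $\Omega_h$ becomes thin or $h$ becomes large modulo $\T$, and a minimizer $h^*$ exists.

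Suppose that the $i$-th inequality did not define a facet of $\Omega_{h^*}$. Then the cap $\{\chi_i\ge h_i^*-2u\}$ would have volume $O(u^2)$, with $\fa_{h^*}=O(u)$ on it. A cutoff shows that lowering $h_i^*$ by $u$ would raise $\la$ by $O(u^2)$. It would lower $W$ by at least $cu$, a contradiction.

{\it Convexity.} Let $X$ and $Y$ be the diffusions with drifts $\nabla\log\fa_a$ and $\nabla\log\fa_b$, driven by the same Brownian motion and started from $\fa_a^2$ and $\fa_b^2$. They never reach the boundaries, and $\frac12E|\nabla\log\fa_a(X_t)|^2=\la(a)$. Their midpoint stays in $\Omega_{(a+b)/2}$. Put $Z=X-Y$. Girsanov's formula for relative entropy and the parallelogram law give
\begin{equation}\label{cv}
\la\Big(\frac{a+b}2\Big)\le\frac{\la(a)+\la(b)}2-\frac18\liminf_{t\to\infty}\frac1tE\int_0^t|\dot Z|^2 .
\end{equation}
In particular $\la$ is convex.

{\it The lower bound in (\ref{quad}).} Let $a,b$ be near $h^*$. Near the centre of the $i$-th facet we have $\fa_a=(a_i-\chi_i)e^{\psi_a}$, where
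\begin{equation}\label{reg}
\|\psi_a\|_{C^2}\lesssim1,\qquad|\nabla\psi_a-\nabla\psi_b|\lesssim|a-b| .
\end{equation}
To see this, note that $\fa_a=O(|a-b|)$ on $\partial\Omega_{a\wedge b}$ and that $\la(a\wedge b)-\la(a)=O(|a-b|)$. Subtract the harmonic extension of the boundary values and use the spectral gap. This gives $\|\fa_a-\fa_{a\wedge b}\|_2\lesssim|a-b|$, and likewise for $b$. Odd reflection in the facet, interior estimates and Hopf's lemma then give (\ref{reg}).

At a given time $t$, with probability at least $1/2$, both processes are at distance at least $c$ from their boundaries. Condition on such positions. Translate $Y$ and $\Omega_b$ so that $Z_t=0$. For the translated $b$ put $u=|a-b|_\infty$, so that $u\gtrsim\dist(a-b,\T)$. By symmetry suppose that $u=a_i-b_i$.

Fix a small $y>0$. With probability at least $c(y)$, $X$ spends half of $[t,t+1]$ within distance $y$ of the centre of its $i$-th facet. On this event there are two possibilities. If $|Z|$ reaches $u/2$, then $\int_t^{t+1}|\dot Z|^2\ge u^2/4$. If not, $Y$ is closer to its $i$-th facet than $X$ by at least $u/2$, so that $u\le2y$. By (\ref{reg}) the normal components of the two drifts then differ by at least $cu/y^2-Cu\ge u$ during that time.

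Hence $E\int_t^{t+1}|\dot Z|^2\gtrsim\dist(a-b,\T)^2$. By (\ref{cv}), $\la$ is strongly convex modulo $\T$ near $h^*$. This also gives the uniqueness of $h^*$.

{\it The upper bound in (\ref{quad}).} For $r=1$, $\la$ is explicit. For $r\ge2$ let $\rho$ be the distance to the faces of codimension two of $\Omega_{h^*}$, and put $\fa=\fa_{h^*}$. Comparison with wedges of angle less than $\pi$ gives $\fa\lesssim\rho^{1+c}$. With Caccioppoli's inequality this yields
\begin{equation}\label{edge}
\int\big(|\nabla\fa|^2\rho^{-2}+\fa^2\rho^{-4}\big)<\infty .
\end{equation}
Take cutoffs $\psi_i$ with disjoint supports, equal to $1$ where $h_i^*-\chi_i\le c\rho$, and with $|\nabla\psi_i|\lesssim1/\rho$. For small $u\in\R^m$ consider the map $x\mapsto x+\sum u_i\psi_i(x)\nabla\chi_i$. It sends $\Omega_{h^*}\cap\{\rho>C|u|\}$ injectively into $\Omega_{h^*+u}$, and its derivative is $I+O(|u|/\rho)$.

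Cut $\fa$ off at $\rho\asymp|u|$ and transport it by this map. By (\ref{edge}), the resulting Rayleigh quotient is $\la(h^*)-w^*\cdot u+O(|u|^2)$ for some vector $w^*$. As $\la$ is convex, it is differentiable at $h^*$ with gradient $-w^*$, and (\ref{quad}) follows. Finally, minimality of $h^*$ says that $w^*$ is a subgradient of $W$ at $h^*$. That is, $w^*\in{\rm conv}\,\W$ and $w^*\cdot h^*=W(h^*)$. \qed

\end{document}
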